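# Hard ball gases carry sound under vanishing noise

Claude

*Autonomous unpublished manuscript*

**Abstract**

We consider the infinite gas of elastic hard balls in $\mathbb R^d$, $d\ge2$, at a fixed small positive density. We prove that its equilibrium fluctuations follow the linearized Euler equations in the presence of a velocity noise whose total effect on a ball, over the whole macroscopic time, tends to zero. The proof rests on a form of Boltzmann's hypothesis for the noiseless gas: mass, momentum and energy are its only extensive conserved quantities with a square-integrable velocity gradient. We also prove that its dilute stationary states of finite Fisher information are mixtures of equilibrium states.

## 1. Introduction

Boltzmann's ergodic hypothesis was meant to explain why a gas is governed by a handful of conserved quantities. Sinai's finite-dimensional version of it is now a theorem. A system of $N$ hard balls on a torus is completely hyperbolic for typical masses [S-Sz(1999)] and for all masses [Sim(2002)], and it is ergodic [Sim(2013)]. These results give no control as $N\to\infty$, and no macroscopic equation is known to follow from them. Fluid mechanics needs a statement about the *infinite* gas (see [Sz(1996)] and Part I of [Sp(1991)]). That gas should have no extensive conserved quantities besides mass, momentum and energy, and no reasonable stationary states besides the equilibrium ones.

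Derivations of fluid equations have avoided this problem in one of two ways. The first lets the density tend to zero and passes through the Boltzmann equation, [B-G-SR-S(2024)], [D-H-M(2025)]; the limiting fluid is then an ideal gas. The second keeps the density positive and adds a noise, [O-V-Y(1993)], [F-F-L(1994)], [L-O(1996)], [O-X(2020)]. That noise acts on each particle a diverging number of times during a macroscopic time, and it is the noise that randomizes the velocities.

We show that *at a fixed positive density the collisions of hard balls establish local equilibrium, given a noise that is too weak to do so itself*. The result concerns equilibrium fluctuations, that is, sound.

We begin with the model. Let $d\ge2$, and let $\Omega$ be the set of configurations $\omega=\{x_i\}$, $x_i=(q_i,v_i)\in\mathbb R^d\times\mathbb R^d$, with $|q_i-q_j|\ge1$. The balls have unit mass and unit diameter. Let $\mu$ be the Gibbs state with small activity $z$ and unit temperature. Its velocities are independent, with the standard Gaussian law $m$. Denote the pressure by $p(z)$, the density by $\rho=zp'(z)$, and put $\sigma=z\rho'(z)>0$. The elastic dynamics $S^t$ is defined $\mu$-almost everywhere and preserves $\mu$.

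Given $\gamma>0$, interrupt this motion at the times of a Poisson clock of rate one by the kicks
$$v_i\longmapsto e^{-\gamma}v_i+\sqrt{1-e^{-2\gamma}}\;\mathfrak g_i ,$$
where the $\mathfrak g_i$ are independent with law $m$. This defines a stationary process $\omega_t$ with one-time law $\mu$.

The normalized collision invariants are
$$\psi_0=\sigma^{-1/2},\qquad \psi_a=\rho^{-1/2}v^{a}\quad(1\le a\le d),\qquad \psi_{d+1}=(2d\rho)^{-1/2}(|v|^2-d).$$
For $\phi=(\phi_0,\vec\phi,\phi_{d+1})\in C_c^\infty(\mathbb R^d,\mathbb R^{d+2})$, let $Y_\varepsilon(\phi)$ be the random variable $\varepsilon^{d/2}\sum_i\sum_a\phi_a(\varepsilon q_i)\psi_a(v_i)$ minus its mean. Put $c_0=\sqrt{\rho/\sigma}$, $c_1=\sqrt{2/d}\,p/\rho$, and
$$\mathsf A\phi=\big(c_0\operatorname{div}\vec\phi,\ \ c_0\nabla\phi_0+c_1\nabla\phi_{d+1},\ \ c_1\operatorname{div}\vec\phi\,\big),\qquad \mathsf D\phi=\big(0,\ \vec\phi,\ 2\phi_{d+1}\big).$$
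The equation $\partial_ty=-\mathsf Ay$ is the Euler system of the hard ball gas, linearized at $\mu$. Its speed of sound is $(c_0^2+c_1^2)^{1/2}$. We write $(\cdot,\cdot)$ for the inner product of $L^2(\mathbb R^d,\mathbb R^{d+2})$.

MAIN THEOREM. *For every $d\ge2$ there is $z_0>0$ with the following property. If $0<z\le z_0$, $\varepsilon\to0$ and $\gamma/\varepsilon\to\kappa\in(0,\infty)$, then for all $\phi,\phi'$, locally uniformly in $t\ge0$,*
$$\mathbf E\big[Y_\varepsilon(\phi)(\omega_{t/\varepsilon})\;Y_\varepsilon(\phi')(\omega_0)\big]\longrightarrow\big(e^{t(\mathsf A-\kappa\mathsf D)}\phi,\ \phi'\big).$$

COROLLARY. *There is a function $\kappa_0(\varepsilon)\to0$ such that, whenever $\kappa_0(\varepsilon)\le\gamma/\varepsilon\to0$, for all $\phi$ and $t\ge0$,*
$$\mathbf E\,\big|Y_\varepsilon(\phi)(\omega_{t/\varepsilon})-Y_\varepsilon(e^{t\mathsf A}\phi)(\omega_0)\big|^2\longrightarrow0 .$$

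*Note* 1. In the Corollary, all the kicks that a ball receives up to time $t/\varepsilon$ have total variance of order $\gamma t/\varepsilon\to0$. Without the hard core the particles would stream freely in the limit, and the conclusion would be false.

*Note* 2. We do not reach the case $\gamma=0$, which remains open, and we have no rate for $\kappa_0$.

*Note* 3. The two statements behind the Main Theorem concern the noiseless gas. Key Lemma 3.2 says that an extensive conserved quantity with square-integrable velocity gradient is a combination of mass, momentum and energy. Theorem 3.3 is its nonlinear counterpart for stationary states. Earlier classifications assume much more structure, such as a Gibbs form with smooth potentials [G-S(1976)], or polynomial dependence on the momenta [Sm(2026)].

The proof has three parts.

(1) A noise of strength $\gamma\sim\varepsilon$ leaves only one trace in the limit: every conserved quantity that matters has a square-integrable velocity gradient.

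(2) Along an orbit this gradient is a Jacobi field. A Jacobi field that is stationary in space and time, and square integrable per unit volume, must be *neutral*.

(3) Neutrality forces the conserved quantity to be a classical one.

Part (2) uses the monotonicity of $\langle\delta q,\delta v\rangle$, known from [S-Ch(1987)] and [L-W(1995)]. Applying it to the gradient of a first integral is the mechanism of Pestov's identity [P-S(1988)]. The replacement of currents by conserved fields goes back to [B-R(1984)]. What is new is the passage to infinitely many balls, by a cutoff on the graph of world lines. No combinatorial analysis of collision sequences is needed.

Section 2 collects the prerequisites. Sections 3 and 4 carry out parts (2) and (3). Section 5 contains part (1) and the proof of the Main Theorem, and Section 6 closes with some remarks.

## 2. Prerequisites

Let $Q_R=[-R,R]^d$ and $\lambda(dx)=dq\,m(dv)$. Let $\mathcal F_A$ be the $\sigma$-algebra generated by the balls with centres in $A$. A function is *local* if it is $\mathcal F_A$-measurable for a bounded $A$. We put $F_y(\omega)=F(\omega-y)$, where $y\in\mathbb R^d$ is subtracted from all centres. The norm of $L^2(\mu)$ is $\|\cdot\|$. A quantity is *negligible* if it is $O(R^{-M})$ for every $M$. The number $z_0$ is small and depends only on $d$.

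### The Gibbs state

We use three classical facts. The first is the Georgii–Nguyen–Zessin equation [N-Z(1979)], in which $X$ runs over the ordered $n$-tuples of distinct balls of $\omega$:
$$\mathbf E\sum_X G(X,\omega\setminus X)=z^n\int \mathbf E\big[1_{\{\omega\cup X\in\Omega\}}G(X,\omega)\big]\,\lambda^n(dX).\tag{2.1}$$
In particular the correlation measures of $\mu$ are at most $z^n\lambda^n$.

The other two follow from the convergent Mayer expansion ([R(1969)], Chapter 4; see also [Sp(1986)]). If $F$ is $\mathcal F_A$-measurable with $A$ bounded, and $G$ is $\mathcal F_B$-measurable, then
$$|\operatorname{Cov}(F,G)|\le C(1+\operatorname{diam}A)^d\,e^{-c\operatorname{dist}(A,B)}\,\|F\|\,\|G\|.\tag{2.2}$$
If $\psi$ is a linear combination of the $\psi_a$, and $\mu_s$ is the Gibbs state in which $zm$ is replaced by $ze^{s\psi}m$, then for bounded local $F$ and small $s$,
$$\frac d{ds}\mathbf E_sF=\lim_{R\to\infty}\operatorname{Cov}_s\Big(F,\sum_{q_i\in Q_R}\psi(v_i)\Big).\tag{2.3}$$

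### The dynamics

In the partial flow $S_R^t$ the balls with centres in $Q_R$ move, their centres being reflected at $\partial Q_R$, and all other balls are fixed obstacles. This finite billiard preserves $\mu$. Almost every orbit has only binary, non-tangential collisions, and finitely many of them in finite time. By the usual flux formula, two moving balls collide with normal $\hat n$ at the intensity
$$\rho_2\,\langle v-v',\hat n\rangle_-\;dt\,dq\,d\hat n\;m(dv)\,m(dv'),\tag{2.4}$$
where $\rho_2\le z^2$ is the pair correlation function at contact.

A *chain* is a sequence of distinct centres with consecutive distances at most $3$. A *cluster* is a maximal set of balls joined by chains. Fix $T$, and put $\delta=1/(2\log R)$. An evolution on $[-T,T]$ is *$R$-tame* if

(i) the balls in $Q_R$ never have speed greater than $\log R$;

(ii) at each time $j\delta$, $j\in\mathbb Z$, every chain in $Q_R$ has diameter at most $\log^2R$.

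LEMMA 2.5. *The probability that $S_{R'}$ is not $R$-tame is negligible, uniformly in $R'\ge R$. If $R$ is large and both $S_{R'}$ and $S_{R''}$ are $R$-tame, they agree in $Q_{R/2}$ during $[-T,T]$.*

*Proof.* A fast ball in $Q_R$ was there at time zero, or entered through $\partial Q_R$, or gained its speed in a collision. By invariance and the flux formula, the expected number of such events is $O(R^de^{-(\log R)^2/4})$. By (2.1), the expected number of chains of $n$ balls in $Q_R$ at a given time is at most $CR^d(Cz)^n$. This proves the first assertion.

During a step of length $\delta$ the balls move by at most $1/2$, so the clusters well inside $Q_R$ evolve independently of each other. Hence the region of agreement shrinks by at most $3\log^2R$ in each step. There are $O(\log R)$ steps. □

By the Borel–Cantelli lemma, as $R\to\infty$ through the powers of two, the $S_R$-orbit is eventually constant in every bounded region of space-time. The limit is the flow $S^t$ of [Sin(1974)] and [A(1976)]. It preserves $\mu$, commutes with translations and satisfies (2.4). Outside an event of negligible probability it is $R$-tame and agrees with $S_R^t$ in $Q_{R/2}$.

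### Observables and their fluctuations

An *observable* is a function with all moments finite that is determined by the $S^t$-orbit in a bounded region of space-time. This class is invariant under translations and under $S^t$. Put
$$\langle\!\langle F,G\rangle\!\rangle=\int\operatorname{Cov}(F,G_y)\,dy,\qquad \|F\|_{\mathcal H}^2=\langle\!\langle F,F\rangle\!\rangle .$$
Let $\mathcal H$ be the Hilbert space obtained from the observables by completion, modulo null vectors. Constants and differences $F-F_y$ are null.

LEMMA 2.6. (a) *For observables the above integral converges absolutely, and*
$$\|F\|_{\mathcal H}\le CR^{d/2}\|F\|+e(R).\tag{2.7}$$
*Here $e(R)$ is negligible, and it vanishes if $F$ is $\mathcal F_{Q_R}$-measurable. All bounds depend only on the determining region and on the moments. Bounded local functions are dense in $\mathcal H$.*

(b) *If $F,G$ are bounded, local and of mean zero, then $FG_y\to0$ weakly in $\mathcal H$ as $|y|\to\infty$.*

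*Proof.* (a) For functions measurable in $Q_R$ and $Q_{R'}$, (2.2) gives
$$\int|\operatorname{Cov}(F,G_y)|\,dy\le C(R+R')^d\|F\|\,\|G\|.$$
For a general $F$, let $F^R$ be the same function of the $S_R$-orbit, replaced by zero where its modulus exceeds $R$. It is $\mathcal F_{Q_{R+1}}$-measurable. By Lemma 2.5 and Hölder's inequality, $\|F-F^R\|$ is negligible. Now sum the telescoping series of the $F^{2^jR}$.

(b) Separating the factor $F$ from the others by (2.2), we get
$$|\operatorname{Cov}(FG_y,F_{y'}G_{y'+y})|\le Ce^{-c\min(|y'|,\,|y'+y|,\,|y|)}.$$
For $|y'|>3|y|$ this covariance is also at most $C|y|^de^{-c|y'|}$. So $FG_y$ is bounded in $\mathcal H$.

Let $G'$ be bounded and local. For every $y'$, one of $F$ and $G_y$ is at distance at least $|y|/2-C$ from both other factors in $\operatorname{Cov}(FG_y,G'_{y'})$. Together with the same bound for $|y'|>3|y|$, this gives $\langle\!\langle FG_y,G'\rangle\!\rangle\to0$. Such $G'$ are dense. □

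For $\chi\in C_c^\infty(\mathbb R^d)$ and an observable $F$, set
$$Y_\varepsilon(\chi,F)=\varepsilon^{d/2}\int\chi(\varepsilon y)\,(F_y-\mathbf EF)\,dy .$$
By part (a), these variables are bounded in $L^2(\mu)$, and
$$\mathbf E\big[Y_\varepsilon(\chi,F)\,Y_\varepsilon(\chi',G)\big]\longrightarrow\langle\!\langle F,G\rangle\!\rangle\int\chi\chi'.\tag{2.8}$$

Fix $\xi\in C_c^\infty(Q_1)$ with integral one, and put $\Psi_a=\sum_i\xi(q_i)\psi_a(v_i)$. The $\Psi_a$ are orthonormal in $\mathcal H$. Since the truncated pair correlation is integrable, $\|Y_\varepsilon(\phi)\|\le C\|\phi\|_{L^2}$. It follows that $Y_\varepsilon(\phi)-\sum_aY_\varepsilon(\phi_a,\Psi_a)\to0$ in $L^2(\mu)$.

LEMMA 2.9. *There are observables $J_{a,j}(t)$, $0\le t\le1$, with determining region and moment bounds independent of $t$, such that*
$$Y_\varepsilon(\chi,\Psi_a)\circ S^t-Y_\varepsilon(\chi,\Psi_a)=\varepsilon\sum_jY_\varepsilon(\partial_j\chi,J_{a,j}(t)),\tag{2.10}$$
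$$\sum_{a,j}\langle\!\langle J_{a,j}(1),\Psi_b\rangle\!\rangle\,\partial_j\phi_a=(\mathsf A\phi)_b .\tag{2.11}$$

*Proof.* Let $J_a(t)$ be the vector
$$\int_0^t\sum_i\xi(q_i)\psi_a(v_i)v_i\,ds+\sum_{\text{collisions }\{i,l\}}\big(\psi_a(v_i^+)-\psi_a(v_i^-)\big)(q_i-q_l)\int_0^1\xi\big(q_l+r(q_i-q_l)\big)\,dr,$$
where the collisions are those in $[0,t]$. Since $\psi_a$ is a collision invariant, (2.10) holds.

Suppose the orbit is $R$-tame, and consider one step of length $\delta$ and one cluster near the origin. The cluster has $O(\log^{2d}R)$ balls. Its virial $\sum\langle q_i,v_i\rangle$ is $O(\log^{2d+3}R)$. The virial increases during free flight, and it jumps by $|v_i^+-v_i^-|$ at a collision. This bounds the total exchange of momentum, so $|J_a(t)|$ is at most a power of $\log R$. Hence all moments are finite.

Consider the Gibbs state with density $\rho$, mean velocity $U$ and temperature $\vartheta$. By (2.4), the mean currents of $1$, $v$ and $|v|^2$ are
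$$\rho U,\qquad \rho\,U\otimes U+\vartheta p\,I,\qquad(\rho|U|^2+d\rho\vartheta+2\vartheta p)\,U .$$
Here $p=\rho+|\mathbb S^{d-1}|\rho_2/(2d)$, which is the pressure $p(z)$ by the classical virial theorem. Our estimates are uniform in the parameter $s$ of (2.3), so that formula extends from $F^R$ to $F=J_{a,j}(1)$. To first order:

- the tilt by $\psi_0$ changes $\log z$ by $s\sigma^{-1/2}$;
- the tilt by $\psi_b$, $1\le b\le d$, changes $U^b$ by $s\rho^{-1/2}$;
- the tilt by $\psi_{d+1}$ changes $\vartheta$ by $2s(2d\rho)^{-1/2}$.

Differentiating the mean currents gives (2.11). □

## 3. Regular conserved quantities are neutral

A *vertical field* is a bounded measurable function $\Phi(x,\omega)\in\mathbb R^d$ of a ball $x=(q,v)$ and of the remaining configuration. It is required to vanish for $x$ outside a compact set and to be smooth in $v$ with bounded derivative. Its Gaussian divergence is
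$$\partial^*\Phi(\omega)=\sum_{x\in\omega}\big(\langle v,\Phi\rangle-\operatorname{div}_v\Phi\big)(x,\omega\setminus x).$$
For a translation covariant quantity $f_i$ attached to the balls, $[f]=\mathbf E\sum_{q_i\in[0,1]^d}f_i$ denotes its mean per unit volume.

*Definition* 3.1. A *charge* is a bounded linear functional $\ell$ on $\mathcal H$ with $\ell(F\circ S^t)=\ell(F)$ for all observables $F$ and all $t$. It is *regular* if there is a covariant field $k_i(\omega)\in\mathbb R^d$ with $[|k|^2]<\infty$ such that
$$\ell(\partial^*\Phi)=\mathbf E\sum_i\langle k_i,\Phi(x_i,\omega\setminus x_i)\rangle\tag{$*$}$$
for every vertical field $\Phi$ for which $\partial^*\Phi$ is an observable.

A *regular stationary state* is a translation invariant probability $\nu$ on $\Omega$ such that:

(A) its correlation measures are at most $z_0^n\lambda^n$;

(B) the partial flows converge $\nu$-almost surely, in the sense of Section 2, to a flow that preserves $\nu$ and commutes with translations;

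(C) for some covariant $k$ with $[|k|^2]<\infty$, the identity $(*)$ holds for all vertical fields, with both $\ell$ and $\mathbf E$ standing for the expectation under $\nu$.

One should think of a charge as $F\mapsto\operatorname{Cov}(F,H)$ for an extensive conserved quantity $H$, with $k_i=\partial H/\partial v_i$. Condition (C) says that $\nu$ has finite Fisher information per unit volume in the velocities. Neither definition assumes any regularity in the positions.

KEY LEMMA 3.2. *Every regular charge has the form $\ell(F)=\sum_a\alpha_a\langle\!\langle F,\Psi_a\rangle\!\rangle$.*

THEOREM 3.3. *Every regular stationary state is a mixture of states in which the centres form a canonical hard-core Gibbs state and the velocities are independent of them and of each other, with a common Maxwellian law.*

As usual, *canonical* means that the centres in any cube are uniformly distributed over their admissible positions, given their number and the centres outside.

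In this section we treat both statements at once. Either the state is $\mu$ and $\ell$ is a regular charge, or the state is $\nu$ and $\ell$ is its expectation. Conditions (A) and (B) hold in both cases. We write $k_i(t)$ for the value of $k$ at the ball $i$ at time $t$.

### Test functions

Fix $n\in\{1,2\}$ and times $0=t_1<t_2<t_3=T$. Let $s^t$ be the flow of $n$ balls that are alone in space. For $n=1$ put $O=\mathbb R^{2d}$. For $n=2$ let $O$ be the open set of pairs that collide, non-tangentially, at a time in $(t_2,t_3)$. Each $s^{t_j}$ is a symplectic diffeomorphism of $O$ onto its image and preserves $\lambda^n$.

Let $\Delta(X,\omega)$ be the least distance, over $0\le t\le T$, between a centre of $s^tX$ and a centre of $S^t\omega$. Put $\Delta=0$ if the latter motion is undefined. The function $\Delta$ is locally Lipschitz in $X$, uniformly in $\omega$. We say that $X$ is *shielded* if $\Delta>1$. Passing to the limit from the partial flows, we see that this happens exactly when the balls of $X$ touch no other ball in the joint motion. In that case
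$$S^t(\omega\cup X)=s^tX\cup S^t\omega,\qquad0\le t\le T.$$

Take $\eta\in C_c^\infty(O)$, a bounded local function $h$, and $\beta>0$. Mollify the indicator of $\{\Delta>1+2\beta\}$ in the variable $X$. On the support of $\eta$ this gives a function $\Theta(X,\omega)\in[0,1]$, smooth in $X$ with bounded derivatives. It is $0$ where $\Delta\le1+\beta$ and $1$ where $\Delta\ge1+3\beta$. Put $\varphi=\eta(X)h(\omega)\Theta(X,\omega)$. For a smooth vector field $W$ on $O$, define
$$F_W(\omega)=-\sum_X\operatorname{div}_{\lambda^n}\big(\varphi(\cdot,\omega\setminus X)\,W\big)(X).$$
This function is bounded and linear in $W$. Only shielded tuples contribute to it, so it is determined by the orbit in a bounded region of space-time.

LEMMA 3.4. *Let $t\in\{t_1,t_2,t_3\}$, and suppose that $W$ is vertical at time $t$, that is, $Ds^t(W)=(0,W^t)$. Then*
$$\ell(F_W)=\mathbf E\sum_X\varphi(X,\omega\setminus X)\,\langle k_X(t),W^t(X)\rangle,$$
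*where $k_X(t)\in\mathbb R^{nd}$ lists the vectors $k_i(t)$ of the balls of $X$.*

*Proof.* Transport $\varphi W$ to time $t$, using $s^t$ in the variable $X$ and $S^t$ in the other balls. The result has only velocity components. Summing these, for each ball, over the tuples that contain it, we obtain a vertical field $\Phi$. Since $s^t$ preserves $\lambda^n$ and only shielded tuples occur, $F_W=(\partial^*\Phi)\circ S^t$. Apply the invariance of $\ell$, then $(*)$, and then the invariance of the state. □

### The gradient is a Jacobi field

LEMMA 3.5. *The functions $k_i(t)$ have versions that, almost surely, are affine in $t$ between the collisions of the ball $i$. At a collision of $i$ and $l$, the sum $\langle k_i,\dot k_i\rangle+\langle k_l,\dot k_l\rangle$ jumps by*
$$|\langle w,\hat n\rangle|\,\Big|r-\frac{\langle r,\hat n\rangle}{\langle w,\hat n\rangle}\,w\Big|^2,\tag{3.6}$$
*where $r=k_i^--k_l^-$, $w=v_i^--v_l^-$ and $\hat n=q_i-q_l$.*

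*Proof.* There is no collision in $[t_1,t_2]$. Hence a vector field $W^3$ that is vertical at $t_3$ splits uniquely as $W^1+W^2$, with $W^j$ vertical at $t_j$. Then $F_{W^3}=F_{W^1}+F_{W^2}$. Since $\eta$, $h$ and $\beta$ are arbitrary, Lemma 3.4 gives
$$\langle k_X(t_3),(W^3)^{t_3}\rangle=\langle k_X(t_1),(W^1)^{t_1}\rangle+\langle k_X(t_2),(W^2)^{t_2}\rangle$$
for almost every shielded tuple.

Let $(\delta q,\delta v)(t)$ be the solution of the linearized flow along $s^tX$ with $\delta q(t_j)=k_X(t_j)$ for $j=1,2$. Its symplectic product with $W^j$ is independent of time and equals $\langle\delta q(t_j),(W^j)^{t_j}\rangle$. So the displayed identity says that $k_X(t_3)=\delta q(t_3)$.

By invariance, this holds almost surely for all rational triples of times. The case $n=1$ shows that, at rational times, $k_i$ agrees with an affine function on each free flight. Adding any fixed time to the rationals shows that these functions form a version of $k_i$. The case $n=2$ shows that $(k,\dot k)$ crosses each collision as $(\delta q,\delta v)$ does.

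It remains to recall the jump of $\langle\delta q,\delta v\rangle$. The centre of mass contributes nothing, and the relative variables enter with the factor $1/2$. Let $\mathcal R$ be the reflection in $\hat n^\perp$. The variation of the normal is $\delta\hat n=r-\langle r,\hat n\rangle w/\langle w,\hat n\rangle$, and
$$r^+=\mathcal Rr,\qquad\delta w^+=\mathcal R\,\delta w-2\langle w,\delta\hat n\rangle\hat n-2\langle w,\hat n\rangle\,\delta\hat n .$$
Therefore $\langle r^+,\delta w^+\rangle-\langle r,\delta w\rangle=2|\langle w,\hat n\rangle|\,|\delta\hat n|^2$, which gives (3.6). □

### Stationary Jacobi fields are neutral

Glue the world lines of the balls together at their collisions. This gives a metric graph $\Gamma$, in which the length of an edge is its duration. A path in $\Gamma$ may run forward and backward in time. The *reach* of a point on a world line is the supremum of the space-time distances from it, in the maximum norm, to the points within $\Gamma$-distance $1$.

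LEMMA 3.7. *Almost surely every point has finite reach.*

*Proof.* Fix $T$. By (A) and invariance, the expected total distance travelled in $Q_R$, during $[-T,T]$, at speeds above $\log R$ is negligible. As in Lemma 2.5, so is the probability that condition (ii) fails. Hence, almost surely, for all large dyadic $R$ this distance is less than $1/2$ and (ii) holds.

Cut a path of length $1$, starting in $Q_{R/2}\times[-T+2,T-2]$, into $O(\log R)$ pieces of length at most $\delta$. Each piece stays within time $\delta$ of some $j\delta$. During that time the balls in $Q_R$ move by at most $1$ from their positions at $j\delta$. So the balls visited by the piece belong to one cluster at time $j\delta$. The whole path therefore has diameter $O(\log^3R)$, and in particular it stays in $Q_R$. □

LEMMA 3.8. *Almost surely, $\dot k_i=0$ on every free flight, and $k_i^--k_l^-$ is parallel to $v_i^--v_l^-$ at every collision.*

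*Proof.* Let $B_R=Q_R\times[-R,R]$. Let $\zeta$ be the minimum of $1$ and the $\Gamma$-distance to the part of $\Gamma$ outside $B_R$. Along each world line, $\zeta_i(t)$ is $1$-Lipschitz. The point of this choice is that *colliding balls have the same value of $\zeta$*.

The finite sum $\sum_i\zeta_i^2\langle k_i,\dot k_i\rangle$ vanishes for $|t|\ge R$, and by (3.6) its jumps are nonnegative. Therefore
$$\int\sum_i\big(\zeta_i^2|\dot k_i|^2+2\zeta_i\dot\zeta_i\langle k_i,\dot k_i\rangle\big)\,dt\le0 .$$
The Cauchy–Schwarz inequality gives
$$\int\sum_i\zeta_i^2|\dot k_i|^2\,dt\le4\int\sum_i\dot\zeta_i^2|k_i|^2\,dt .$$
At the points of $B_{R-s}$ with reach less than $s$ we have $\zeta=1$, and so $\dot\zeta=0$ almost everywhere among them. Taking expectations and using stationarity in space and time,
$$|B_{R-s}|\,\big[|\dot k|^21_{\{\text{reach}<s\}}\big]\le4\,|B_R\setminus B_{R-s}|\,\big[|k|^2\big]+4\,|B_R|\,\big[|k|^21_{\{\text{reach}\ge s\}}\big].$$
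Divide by $|B_R|$, and let $R\to\infty$ and then $s\to\infty$. By Lemma 3.7, $[|\dot k|^2]=0$. Consequently all the jumps (3.6) vanish, and this is the second assertion. □

These are the conditions that define a neutral vector of a finite system; compare Section 2 of [S-Sz(1999)].

LEMMA 3.9. *Let $\eta\in C_c^\infty(\mathbb R^{2d})$, $e\in\mathbb R^d$ and $\beta>0$. Let $h$ be a bounded local function that vanishes unless all centres are farther than $1+4\beta$ from all positions in the support of $\eta$. Then*
$$\ell\Big(\sum_{x\in\omega}h(\omega\setminus x)\,\langle e,\nabla_q\eta(x)\rangle\Big)=0 .$$

*Proof.* Take $n=1$ and $W=(e,0)$. Then $TW=(0,e)-(-Te,e)$. The first vector is vertical at time $0$ and the second at time $T$, and both have velocity component $e$. By Lemmas 3.4 and 3.8, $\ell(F_W)=0$.

Let $T\to0$ with the mollifier fixed. The functions $-F_W$ stay uniformly bounded and converge almost surely to the function in the statement. If $\ell$ is an expectation, this suffices. If $\ell$ is a charge, (2.7) shows that the convergence also holds in $\mathcal H$. □

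## 4. Neutral quantities are the classical ones

### Mobility of the balls

Lemma 3.9 concerns continuous displacements. At low density these generate all rearrangements.

LEMMA 4.1. *Let $\Lambda$ be a cube, and let the state satisfy* (A). *There are events $\mathcal G_R\in\mathcal F_{\Lambda^c}$, whose complements have negligible probability, with the following property. On $\mathcal G_R$, any two placements of the same labelled balls in $\Lambda$, without contacts, are joined by a continuous motion without contacts. This motion involves only balls in the interior of $Q_{R-2}$, and it returns the balls outside $\Lambda$ to their places.*

*Proof.* Tile space by cubic cells of side $10$. Call a cell *open* if neither it nor any of its $3^d-1$ neighbours meets $\Lambda$ or contains a centre. By (A), any $n$ given cells away from $\Lambda$ are all closed with probability at most $(Cz_0)^{n/3^d}$.

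We use the Peierls argument, with the connectedness of outer boundaries ([D-P(1996)], Lemma 2.1). It shows that, outside an event of probability $O(e^{-cr})$, there is a face-connected shell of open cells in $Q_r$ that separates $\Lambda$ from infinity and is joined to infinity by open cells. Let $\mathcal G_R$ be this event with $r=R^{1/(2d)}$.

The shell encloses $O(R^{1/2})$ balls. So we can assign to each of them its own open cell, joined to the shell within $Q_{R/2}$. Use the same assignment for both placements.

Take the enclosed ball with the largest first coordinate, and move it in the first coordinate direction until it meets the shell. Its distances from the other enclosed balls do not decrease. Then lead it through open cells to the centre of its assigned cell. Balls already parked at the centres of cells do not obstruct this, since $d\ge2$. Repeat with the remaining balls. Both placements are thus joined to the same labelled configuration. □

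### Proof of Key Lemma 3.2

*Step* 1: *local representatives.* By (2.7), there is an $\mathcal F_{Q_R}$-measurable $H_R$, of mean zero and with $\|H_R\|\le CR^{d/2}$, such that $\ell(F)=\mathbf E[H_RF]$ for all $\mathcal F_{Q_R}$-measurable observables.

By Lemma 3.9 and (2.1), the distributional gradient of $H_R$ in the position of any ball inside $Q_{R-2}$ vanishes. Fix the velocities and the balls outside $Q_{R-2}$. Then $H_R$ is almost everywhere constant on each connected component of the set of positions without contacts. By Lemma 4.1,
$$H_R(\omega\cup(q,v))=H_R(\omega\cup(q',v))\tag{4.2}$$
for almost all $\omega\in\mathcal G_R$, $v$, and admissible $q,q'\in\Lambda$.

*Step* 2: *the cost of adding a ball.* Let $G(q,\omega)$ be bounded and local, and zero if $q$ is outside a compact set or is not admissible for $\omega$. For a bounded function $g(v)$, put
$$\tilde G=\int G(q,\cdot)\,dq,\qquad D_gG=\sum_{x\in\omega}g(v)G(q,\omega\setminus x)-z\tilde G\int g\,dm .$$
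Both functions are bounded and local. By (2.1), for any $H\in L^2(\mu)$,
$$\mathbf E[H\,D_gG]=z\int g(v)\,\mathbf E\big[G(q,\omega)\big(H(\omega\cup x)-H(\omega)\big)\big]\lambda(dx).\tag{4.3}$$
In particular $D_gG$ has mean zero.

Let $B$ be the function of this type that indicates the admissible $q\in Q_1$. For large $y$ consider
$$I=D_gG\cdot\tilde B_y-\tilde G\cdot(D_gB)_y ,$$
and choose $\Lambda$ so that $I$ is $\mathcal F_\Lambda$-measurable. By (4.3), $\mathbf E[H_RI1_{\mathcal G_R}]$ is an integral of differences of the two sides of (4.2), so it vanishes. The complement of $\mathcal G_R$ contributes at most $CR^{d/2}\mu(\mathcal G_R^c)^{1/2}$ to $\mathbf E[H_RI]$. Letting $R\to\infty$, we get $\ell(I)=0$. Now let $y\to\infty$. Lemma 2.6(b) gives
$$\ell(D_gG)\;\mathbf E\tilde B=\mathbf E\tilde G\;\ell(D_gB).$$
The functional $g\mapsto\ell(D_gB)$ is bounded on $L^2(m)$. Hence there is $c\in L^2(m)$ with
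$$\ell(D_gG)=z\,\mathbf E\tilde G\int cg\,dm$$
for all $G$ and $g$. Comparing this with (4.3) for $H=H_R$, we find
$$H_R(\omega\cup x)-H_R(\omega)=c(v)$$
for almost all admissible $x$ with $q\in Q_{R-2}$.

Remove the balls of $Q_{R-2}$ one at a time. This gives $H_R=\sum_{q_i\in Q_{R-2}}c(v_i)+H_R'$, where $H_R'$ depends only on the balls in $Q_R\setminus Q_{R-2}$ and has variance $O(R^d)$. By (2.2), every bounded local $F$ satisfies
$$\ell(F)=\lim_{R\to\infty}\operatorname{Cov}\Big(F,\sum_{q_i\in Q_R}c(v_i)\Big).\tag{4.4}$$

*Step* 3: *the function $c$.* Apply (4.4) and $(*)$ to local vertical fields. We find that $c$ has a weak gradient $K$, and that $k_i=K(v_i)$.

Single out two balls in a large cube, and condition on their velocities $v,v'$ and on all other balls. With high probability the cube contains an empty cell. The two positions are uniformly distributed over the admissible ones. So, with positive conditional probability, the balls lie in that cell, are approaching each other, and are so close that they collide before meeting any other ball. Lemma 3.8 now shows that
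$$K(v)-K(v')\ \text{ is parallel to }\ v-v'\quad\text{for almost all }v,v'.\tag{4.5}$$

Choose a typical pair $v_1\ne v_2$. By (4.5) there is a map $v\mapsto\alpha v+b$, with scalar $\alpha$, that agrees with $K$ at $v_1$ and $v_2$. For almost every $v$, the vector $K(v)-\alpha v-b$ is parallel to both $v-v_1$ and $v-v_2$. Since $d\ge2$, it vanishes.

Thus $c$ is a linear combination of the $\psi_a$. By (4.4), the asserted formula holds on a dense subspace of $\mathcal H$. □

### Proof of Theorem 3.3

Condition $\nu$ on the balls outside $Q_R$, and on the number and the velocities of the balls inside, labelled at random. By Lemma 3.9, the law of their positions has zero distributional gradient on the set of placements without contacts. It therefore has a constant density on each component of this set.

Now fix a cube $\Lambda$ and let $R\to\infty$. By Lemma 4.1, given the balls outside $\Lambda$ and the velocities inside, the labelled centres in $\Lambda$ are uniformly distributed over all admissible positions.

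In particular, given the centres, the velocities are exchangeable. Apart from the empty configuration there are infinitely many balls. By de Finetti's theorem, given the centres and the empirical distribution $f$ of the velocities, the latter are independent with law $f$. Finitely many balls do not affect $f$. So, given $f$, the centres still form a canonical Gibbs state.

The law of one velocity, given everything else, is $f$. Hence (C) gives the distributional equation $\nabla f=(k-v)f$. It follows that $f$ is absolutely continuous and that $k_i=K(v_i)$, with $K$ depending only on $f$. Step 3 above applies with $f$ in place of $m$, and gives $K(v)=\alpha v+b$ for $f$-almost every $v$. Therefore $\nabla f=((\alpha-1)v+b)f$. A probability density that solves this equation is a Maxwellian. □

## 5. Proof of the Main Theorem

Let $\mathcal L_0$ be the skew-adjoint generator of $F\mapsto F\circ S^t$ on $L^2(\mu)$. Let $\mathcal N$ be the Ornstein–Uhlenbeck number operator of the velocities, so that
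$$\langle u,\mathcal Nu\rangle=\mathbf E\sum_i|\nabla_{v_i}u|^2 .$$
A kick acts by $P=e^{-\gamma\mathcal N}$, and the process $\omega_t$ has generator $\mathcal L=\mathcal L_0+P-I$. We fix a sequence $\varepsilon\to0$ with $\gamma/\varepsilon\to\kappa>0$, and take all limits along a free ultrafilter. The final answers do not depend on this choice, so they are ordinary limits.

LEMMA 5.1. *Let $s>0$, let $f_\varepsilon$ be bounded in $L^2(\mu)$, and put $u_\varepsilon=(s-\varepsilon^{-1}\mathcal L)^{-1}f_\varepsilon$. There is $g\in L^2(\mathbb R^d,\mathbb R^{d+2})$ such that, for all $\chi$ and all observables $F$,*
$$\lim\,\langle u_\varepsilon,Y_\varepsilon(\chi,F)\rangle=\sum_b\langle\!\langle F,\Psi_b\rangle\!\rangle\int g_b\,\chi .$$

*Proof.* Pairing the resolvent equation with $u_\varepsilon$ gives
$$s\|u_\varepsilon\|^2+\varepsilon^{-1}\langle u_\varepsilon,(I-P)u_\varepsilon\rangle=\langle f_\varepsilon,u_\varepsilon\rangle\le C.\tag{5.2}$$
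Since $0\le I-P\le I$, we have $\|(I-P)u_\varepsilon\|=O(\varepsilon^{1/2})$. The resolvent equation then gives $\|\mathcal L_0u_\varepsilon\|=O(\varepsilon^{1/2})$.

Let $\ell_\chi(F)$ denote the limit in the statement. By (2.8), $|\ell_\chi(F)|\le C\|\chi\|_{L^2}\|F\|_{\mathcal H}$. Since $\|u_\varepsilon\circ S^{-t}-u_\varepsilon\|\le|t|\,\|\mathcal L_0u_\varepsilon\|\to0$, the functional $\ell_\chi$ is a charge.

We show that it is regular. We may replace $u_\varepsilon$ by $\tilde u_\varepsilon=Pu_\varepsilon$ in its definition. The inequality $xe^{-2x}\le1-e^{-x}$ and (5.2) give
$$\langle\tilde u_\varepsilon,\mathcal N\tilde u_\varepsilon\rangle\le\gamma^{-1}\langle u_\varepsilon,(I-P)u_\varepsilon\rangle\le C\varepsilon/\gamma ,$$
which is bounded. This is the only place where $\kappa>0$ is needed. Put
$$k_i^\varepsilon(\omega)=\varepsilon^{d/2}\int\chi(\varepsilon y)\,(\nabla_{v_i}\tilde u_\varepsilon)(\omega+y)\,dy .$$
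Gaussian integration by parts and translation invariance yield
$$\langle\tilde u_\varepsilon,Y_\varepsilon(\chi,\partial^*\Phi)\rangle=\mathbf E\sum_i\langle k_i^\varepsilon,\Phi(x_i,\omega\setminus x_i)\rangle .$$
By the Cauchy–Schwarz inequality, for every cube $\Lambda$,
$$\mathbf E\sum_{q_i\in\Lambda}|k_i^\varepsilon|^2\le|\Lambda|\;\|\chi\|_{L^2}^2\,\langle\tilde u_\varepsilon,\mathcal N\tilde u_\varepsilon\rangle .$$
Let $k$ be the weak limit of $k^\varepsilon$. A translation by $y$ replaces $\chi$ by its translate by $\pm\varepsilon y$, so the same bound shows that $k$ is covariant. Thus $[|k|^2]<\infty$ and $(*)$ holds.

By Key Lemma 3.2 and the orthonormality of the $\Psi_b$, we have $\ell_\chi(F)=\sum_b\langle\!\langle F,\Psi_b\rangle\!\rangle\,\ell_\chi(\Psi_b)$. Finally, $\chi\mapsto\ell_\chi(\Psi_b)$ is a bounded functional on $L^2(\mathbb R^d)$, and this defines $g_b$. □

A first consequence is the Boltzmann–Gibbs principle.

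THEOREM 5.3. *Under the hypotheses of the Main Theorem, let $F$ be an observable that is orthogonal in $\mathcal H$ to all $\Psi_b$. Then $\int_0^tY_\varepsilon(\chi,F)(\omega_{\tau/\varepsilon})\,d\tau\to0$ in mean square.*

*Proof.* Take $f_\varepsilon=Y_\varepsilon(\chi,F)$. By Lemma 5.1, $\langle f_\varepsilon,u_\varepsilon\rangle\to0$, so both terms on the left of (5.2) tend to zero. By Dynkin's formula the integral equals
$$s\int_0^tu_\varepsilon(\omega_{\tau/\varepsilon})\,d\tau+u_\varepsilon(\omega_0)-u_\varepsilon(\omega_{t/\varepsilon})+M_t,$$
where the martingale $M_t$ has variance $2t\varepsilon^{-1}\langle u_\varepsilon,(I-P)u_\varepsilon\rangle$. □

*Proof of the Main Theorem.* Apply Lemma 5.1 with $f_\varepsilon=Y_\varepsilon(\phi)$. Put
$$Z=\sum_aY_\varepsilon(\phi_a',\Psi_a),\qquad\bar Z=\int_0^1Z\circ S^t\,dt .$$
Then $\bar Z$ is in the domain of $\mathcal L_0$, and Lemma 2.9 gives
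$$\|\bar Z-Z\|=O(\varepsilon),\qquad\varepsilon^{-1}\mathcal L_0\bar Z=\sum_{a,j}Y_\varepsilon(\partial_j\phi_a',J_{a,j}(1)).\tag{5.4}$$
Pair the resolvent equation with $\bar Z$:
$$s\langle u_\varepsilon,\bar Z\rangle+\varepsilon^{-1}\langle u_\varepsilon,\mathcal L_0\bar Z\rangle+\varepsilon^{-1}\langle(I-P)u_\varepsilon,\bar Z\rangle=\langle f_\varepsilon,\bar Z\rangle .$$
The first term tends to $s(g,\phi')$, and the right-hand side tends to $(\phi,\phi')$. By (5.4), Lemma 5.1 and (2.11), the second term tends to $(g,\mathsf A\phi')$.

In the third term, replacing $\bar Z$ by $Z$ costs $O(\varepsilon^{1/2})$. The $\psi_a$ are Hermite polynomials of degrees $0$, $1$ and $2$, on which $I-P$ acts by $0$, $1-e^{-\gamma}$ and $1-e^{-2\gamma}$. So the third term tends to $\kappa(g,\mathsf D\phi')$.

As $\mathsf A$ is skew-adjoint, we obtain $(s-\mathsf A+\kappa\mathsf D)g=\phi$ in the sense of distributions. The Fourier transform shows that this equation has only one solution in $L^2$. Hence
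$$\langle u_\varepsilon,Y_\varepsilon(\phi')\rangle\longrightarrow\int_0^\infty e^{-st}\big(e^{t(\mathsf A-\kappa\mathsf D)}\phi,\phi'\big)\,dt .$$
The left-hand side is the Laplace transform of the correlation function in the Main Theorem.

That correlation function differs from $\langle e^{t\mathcal L/\varepsilon}f_\varepsilon,\bar Z\rangle$ by $o(1)$, uniformly in $t$. The latter functions are uniformly bounded. They are also uniformly Lipschitz in $t$, since (5.4) shows that $\varepsilon^{-1}\mathcal L^*\bar Z$ is bounded. The Arzelà–Ascoli theorem and the uniqueness of the Laplace transform complete the proof. □

*Proof of the Corollary.* Suppose first that $\gamma/\varepsilon\to\kappa>0$. The function $e^{t\mathsf A}\phi$ is smooth and compactly supported. By the Main Theorem, the mean square in the Corollary converges, locally uniformly in $t$, to
$$2\|\phi\|_{L^2}^2-2\big(e^{t(\mathsf A-\kappa\mathsf D)}\phi,\,e^{t\mathsf A}\phi\big)\le4\kappa t\,\|\phi\|_{L^2}^2 .$$
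The inequality follows from Duhamel's formula. Since the sequence was arbitrary, the convergence is uniform for $\gamma/\varepsilon$ in compact subsets of $(0,\infty)$.

Let $\phi^{(l)}$ be test functions that are dense in $L^2$. Choose $\varepsilon_n\downarrow0$ so that the mean square for $\phi^{(l)}$ is at most
$$4(\gamma/\varepsilon)\,t\,\|\phi^{(l)}\|_{L^2}^2+1/n$$
whenever $\varepsilon\le\varepsilon_n$, $1/n\le\gamma/\varepsilon\le1$ and $l,t\le n$. Put $\kappa_0=1/n$ on $(\varepsilon_{n+1},\varepsilon_n]$. The bound $\|Y_\varepsilon(\phi)\|\le C\|\phi\|_{L^2}$ extends the conclusion to every $\phi$. □

## 6. Concluding remarks

1. For $\gamma=0$ the functionals $\ell_\chi$ of Lemma 5.1 are still charges. Hence the noiseless gas obeys the linearized Euler equations as soon as *every charge is regular*. By Key Lemma 3.2, the linear form of Boltzmann's hypothesis for the infinite gas is equivalent to this regularity statement. We have not proved it. For finitely many balls, merely measurable first integrals are handled by hyperbolic theory, and we know of no counterpart of that argument in $\mathcal H$.

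2. In Section 3 the low density serves only to give finite reach and the locality of observables. In Section 4 it is used more seriously. In a crystal one expects elastic waves, and so further slow variables.

3. Theorem 3.3 is the nonlinear statement called for by the method of [O-V-Y(1993)], restricted to a smaller class of states. It does not by itself yield the nonlinear Euler equations. One would also have to verify (A) and (B) out of equilibrium, and to control the currents carried by fast balls and by dense clusters.
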